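\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{setting}[lemma]{Setting}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\ff}{\mathbf F}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\mm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\hk}{\mathbf p}
\newcommand{\les}{\lesssim}

\begin{document}
\title{Sharp weak convergence rates for space-time discrete approximation schemes for the singular stochastic Burgers equation and the KPZ equation}
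\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that explicit finite difference schemes for the stochastic Burgers equation driven by the derivative of space-time white noise, and for the KPZ equation, converge in law with every order below $1$ in the mesh size. The order $1$ cannot be improved, and it is twice the order allowed by the regularity of the KPZ solution. For one-point distributions of the height the upper bound holds in total variation. The numerical flux is a general smooth, even, and reflection symmetric function of the local gradients, so the result also gives a sharp rate in a lattice version of the weak universality theorem of Hairer and Quastel. The proof rests on (i) bounds of all orders for the expansion of the discrete flow in the coupling constant and (ii) a corrected Cole--Hopf transform whose leading error is a martingale.
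\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the speed at which the laws of explicit space-time discrete approximations converge to the law of the solution of the stochastic Burgers equation
\begin{equation}\label{eq:SBE}
\partial_t u=\partial_x^2u+\lambda\,\partial_x(u^2)+\partial_x\dot W
\end{equation}
on $\T=\R/\Z$, where $\dot W$ is space-time white noise. The nonlinearity in \eqref{eq:SBE} is not globally monotone. It is not even classically defined, since $u$ is a distribution. The solution is $u=\partial_xh$, where $h$ is the Cole--Hopf solution of the KPZ equation (see Bertini \& Giacomin~\cite{BG}).

Much is known when the noise is regular enough for $u$ to be a function. For additive trace-class noise, Hutzenthaler et al.~\cite{HJLP} proved strong convergence rates for explicit schemes and raised the questions of optimal rates and of lower bounds for strong and weak errors. Strong rates were later obtained by Hutzenthaler \& Link~\cite{HL} for multiplicative trace-class noise, by Cui \& Sun~\cite{CS} for space-time white noise, and by Lei \& Su~\cite{LS} for the noise $(-\partial_x^2)^\alpha\dot W$ with $\alpha<1/4$. Weak errors of spectral Galerkin approximations are studied in Br\'ehier et al.~\cite{BCM} and Zhang et al.~\cite{ZZC}. In terms of regularity, \eqref{eq:SBE} corresponds to $\alpha=1/2$.

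For \eqref{eq:SBE} itself, Gubinelli \& Perkowski~\cite{GP} proved convergence of spatial discretizations. Cannizzaro \& Matetski~\cite{CM} proved convergence in probability of explicit space-time discretizations and left the rate open. Gerencs\'er et al.~\cite{GHS} recently showed that the sharp rate in probability for the KPZ equation with mollified noise is $1/2$. Convergence of growth models with non-quadratic nonlinearities to the KPZ equation is known as weak universality; see Hairer \& Quastel~\cite{HQ}, Hairer \& Xu~\cite{HX}, Adhikari \& Chatterjee~\cite{AC}, and Yang~\cite{Yang}.

Simulations of \eqref{eq:SBE} are used to compute distributions, and universality is a statement about distributions. In both cases the relevant quantity is the weak error. For non-singular parabolic equations with regular coefficients the weak order is twice the strong order (see, e.g., Debussche~\cite{Deb} and Conus et al.~\cite{CJK}). We are not aware of such a result for a direct discretization of \eqref{eq:SBE} or of the KPZ equation. The following theorem provides one, for a general flux and away from equilibrium.

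\begin{theorem}\label{thm:main}
Let $T\in(0,\infty)$, $\theta\in(0,1/2)$, $L\in\N$, and let $h_0\colon\T\to\R$ be Lipschitz continuous. Let $F\in C^\infty(\R^{2L})$ and each of its derivatives grow at most polynomially, and assume for all $u=(u_{-L},\dots,u_{L-1})$ that
\[
F(u)=F(-u)=F(u_{L-1},\dots,u_{-L}).
\]
Let $U=(U_{-L},\dots,U_{L-1})$ be a centered Gaussian vector and let $c_0,\lambda\in\R$ satisfy
\begin{equation}\label{eq:constants}
\E[U_iU_j]=\frac1{2\pi}\int_{-\pi}^{\pi}\frac{\cos((i-j)k)\,dk}{2-2\theta+2\theta\cos k},\qquad
c_0=\E F(U),\qquad \lambda=\frac12\sum_{i,j}\E\,\partial_i\partial_jF(U).
\end{equation}
Assume that $\lambda\ne0$. Let $W$ be a white noise on $[0,\infty)\times\T$, let $\cZ$ be the It\^o solution of $\partial_t\cZ=\partial_x^2\cZ+\lambda\cZ\dot W$ with $\cZ(0)=e^{\lambda h_0}$, and let $h=\lambda^{-1}\log\cZ$. For $c\in\R$ and integers $N>2L$ let $t_n=n\theta N^{-2}$, $n_T=\lfloor TN^2/\theta\rfloor$, and $C_{n,x}=[t_n,t_{n+1})\times[\frac xN,\frac{x+1}N)$, and define $h^N_n\colon\Z/N\Z\to\R$ by $h^N_0(x)=h_0(x/N)$ and
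\begin{equation}\label{eq:scheme}
\begin{split}
h^N_{n+1}(x)={}&h^N_n(x)+\theta\big(h^N_n(x+1)-2h^N_n(x)+h^N_n(x-1)\big)\\
&+\frac{\theta}{N}\Big(F\big(\sqrt N d_n(x)\big)\one_{\{|d_n(x)|\le1\}}-c_0-\frac cN\Big)+N\,W(C_{n,x}),
\end{split}
\end{equation}
where $d_n(x)=(h^N_n(x+j+1)-h^N_n(x+j))_{-L\le j<L}$. Write $h^N(t_n,x)=h^N_n(\lfloor Nx\rfloor)$ for $x\in\T$. Then there exists $c\in\R$, depending only on $\theta$ and $F$, for which the following statements hold.
\begin{enumerate}[(i)]
\item\label{it:weak} Let $\varepsilon>0$ and let $f\in C^3(\R^d)$ have derivatives of order at most three of at most polynomial growth. Then there exists $C\in\R$ such that for all $N$, all $n\le n_T$, and all $\R^d$-valued measures $\mu$ on $\T$ of total variation at most $1$ we have
\[
\Big|\E f\Big(\int_\T h^N(t_n,x)\,\mu(dx)\Big)-\E f\Big(\int_\T h(t_n,x)\,\mu(dx)\Big)\Big|\le CN^{-1+\varepsilon}.
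\]
\item\label{it:tv} For all $\varepsilon,t_*>0$ there exists $C\in\R$ such that for all $N$, all $t_n\in[t_*,T]$, and all $x\in\T$ the laws of $h^N(t_n,x)$ and $h(t_n,x)$ have total variation distance at most $CN^{-1+\varepsilon}$.
\item\label{it:lower} There exists $\psi\in L^1(\T)$ with $\int\psi=0$ such that
\[
\limsup_{N\to\infty}\,N\log N\,\Big|\E\Big(\int_\T h^N(t_{n_T},x)\psi(x)\,dx\Big)^2-\E\Big(\int_\T h(t_{n_T},x)\psi(x)\,dx\Big)^2\Big|=\infty.
\]
\end{enumerate}
\end{theorem}

The difference quotients of $h^N$ solve a conservative explicit scheme for \eqref{eq:SBE} in which $c_0$ and $c$ do not appear. Taking $\mu(dx)=-\varphi'(x)\,dx$ in item~\eqref{it:weak} bounds the weak error of $\partial_xh^N$, tested against any absolutely continuous $\varphi$. Item~\eqref{it:lower} shows that the order $1$ is optimal for these observables. The theorem covers the central flux $F(u)=(u_{-1}+u_0)^2/4$ and the Sasamoto--Spohn flux $F(u)=(u_{-1}^2+u_{-1}u_0+u_0^2)/3$ from~\cite{SS}, both with $\lambda=1$. For non-quadratic $F$, \eqref{eq:scheme} is a lattice version of the weakly asymmetric models in~\cite{HQ}, and item~\eqref{it:tv} is a Berry--Esseen-type bound for it. We use neither an invariant measure of the scheme nor a comparison principle.

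The proof runs as follows. Put $\delta=N^{-1/2}$. The process $Z_n=\exp(\lambda h^N_n)$ solves a discrete stochastic heat equation up to a residual $\delta^2Z_nG$, where $G$ is a function of order one of the local gradients. There are about $\delta^{-4}$ time steps and we aim for an error $\delta^2$. We therefore have to gain a factor $\delta^4$ by averaging. To do so, we show that the conditional expectation of $ZG$, taken $r$ steps ahead under the \emph{nonlinear} dynamics, is of size $1/r$ to every order of the expansion in $\delta$ (Proposition~\ref{prop:residual}). The symmetries of $F$ leave only three obstructions to this decay, and these are removed by the choices of $c_0$, $\lambda$, and $c$. The required bounds on the discrete flow follow from a bisection argument (Proposition~\ref{prop:flow}). Summing over $r$ gives a corrector, and $Z$ then agrees up to an error of order $\delta^2$ with the solution of a heat equation driven by a martingale. This martingale differs from the desired noise by a relative error of order $\delta$. Its covariance, however, has a relative error of order $\delta^2$ when tested against H\"older continuous functions. A Lindeberg argument (Proposition~\ref{prop:perturb}) turns this into weak order $1$.

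Several ingredients have a history. Approximate Cole--Hopf transforms with an averaged residual are used in Dembo \& Tsai~\cite{DT}, Funaki \& Quastel~\cite{FQ}, and~\cite{Yang}. Martingale approximation by correctors is classical (see Kipnis \& Varadhan~\cite{KV}). The bisection argument is in the spirit of L\^e's stochastic sewing lemma~\cite{Le}. The extraction of relevant terms by Taylor expansion in Lemma~\ref{lem:decay} is a renormalization group idea (cf.\ Kupiainen \& Marcozzi~\cite{KM}).

We add a comment on optimality. Item~\eqref{it:lower} concerns the exponent in item~\eqref{it:weak}. We do not prove a lower bound for item~\eqref{it:tv} or for smooth $\psi$, and we do not know whether the factor $N^\varepsilon$ can be removed.

Section~\ref{sec:linear} treats the linear dynamics and Section~\ref{sec:expansion} the expansion of the nonlinear dynamics. Section~\ref{sec:she} contains the perturbation estimates for the stochastic heat equation. Theorem~\ref{thm:main} is proved in Section~\ref{sec:rates}.

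\subsection{General setting}

The following setting is in force in the rest of the article. It suffices to consider large $N$.

\begin{setting}\label{set:main}
Assume the hypotheses of Theorem~\ref{thm:main}. Let $\delta=N^{-1/2}$, $\nu=\theta c$, and $\Z_N=\Z/N\Z$. Let $|x|$ be the distance from $x\in\Z_N$ to $0$, let $\omega_\rho(x)=1+|x|/\sqrt\rho$, and let $\bar r=1+r$. For $g\in\R^{\Z_N}$ let $\tau_xg=g(x+\cdot)$, $\nabla g=\tau_1g-g$, $\Delta g=\tau_1g-2g+\tau_{-1}g$, $\Pi g=(\nabla g(j))_{-L\le j<L}$, and
\[
[g]=\max_{x\neq y}\frac{|g(x)-g(y)|}{|x-y|^{1/2}},\qquad w(g)=1+[g],\qquad \|g\|_*=[g]+\delta\|g\|_\infty .
\]
The norms $\|\cdot\|_a$ and the pairing $\langle\cdot,\cdot\rangle$ refer to the counting measure, and $\|\cdot\|_{L^p}$ refers to $\P$. Let $P=\mathrm{Id}+\theta\Delta$ and let $p_r$ be the kernel of $P^r$. Let $\xi_{n+1}(x)=N^{3/2}W(C_{n,x})$, let $\E_n$ be the conditional expectation given $W$ up to time $t_n$, and let $\ff(H)(x)=\theta(F(\Pi\tau_xH)-c_0)$. Define $H_0=\delta^{-1}h^N_0$ and
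\begin{equation}\label{eq:micro}
H_{n+1}=PH_n+\delta\,\ff(H_n)-\delta^3\nu+\xi_{n+1}.
\end{equation}
\end{setting}

The $\xi_n(x)$ are independent centered Gaussian variables of variance $\theta$. We have $h^N_n=\delta H_n$ until an indicator in \eqref{eq:scheme} vanishes. Constants in $\les$ never depend on $N$ or on space and time indices.

We use two standard random walk estimates. Both follow by Fourier inversion and periodization, since $\hat p(k)=1-2\theta+2\theta\cos k$ satisfies $|\hat p(k)|\le e^{-ak^2}$ on $[-\pi,\pi]$ for some $a>0$. For $r\les N^2$, $k\in\{0,1,2\}$, and every $q\geq0$,
\begin{equation}\label{eq:heat}
|\nabla^kp_r(x)|\les\bar r^{-(1+k)/2}\omega_{\bar r}(x)^{-q}.
\end{equation}
If $\hk_t$ is the kernel of $e^{t\partial_x^2}$ on $\T$, and if $1\le r\les N^2$, $t\ge t_1$, $|t-t_r|\le t_2$, and $|Nz-x|\le1$, then
\begin{equation}\label{eq:lclt}
|Np_r(x)-\hk_t(z)|\les Nr^{-1}\omega_r(x)^{-q}.
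\end{equation}
For $\bar r\les\rho$ and $a\in\{1,2\}$, \eqref{eq:heat} gives
\begin{equation}\label{eq:heatdiff}
\big\|\big(p_r(x-\cdot)-p_r(y-\cdot)\big)\omega_\rho^q\big\|_a\les|x-y|^{1/2}\,\bar r^{-a/4}\big(\omega_\rho(x)+\omega_\rho(y)\big)^q .
\end{equation}

\section{Decay estimates for the linear dynamics}\label{sec:linear}

\subsection{Localized functionals}

This subsection introduces a way to say that a function of $H$ depends essentially only on the increments of $H$ within distance $\sqrt\rho$ of the origin. For $1\le\rho\les N^2$ and $q\ge2$ put
\[
|g|_{\rho,q}=\max_{x\ne y}\frac{|g(x)-g(y)|}{|x-y|^{1/2}(\omega_\rho(x)+\omega_\rho(y))^q}\le[g].
\]
A \emph{functional} is a smooth function of $H\in\R^{\Z_N}$ which does not change when a constant is added to $H$. It may also depend on $\xi$. All functionals in Sections~\ref{sec:linear} and~\ref{sec:expansion} have derivatives of polynomial growth in $(H,\xi)$, so we can differentiate under expectations.

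\begin{definition}\label{def:O}
For a family of functionals we write $f=O_\rho(A)$ if for all $k\in\N_0$, $p,q\ge2$, and $\kappa>0$ there exist $C$ and $m$, independent of $N$ and of the member of the family, such that for all deterministic $H,g_1,\dots,g_k$ we have
\[
\big\|D^kf(H)[g_1,\dots,g_k]\big\|_{L^p}\le CN^\kappa A\,w(H)^m\prod_{i=1}^k|g_i|_{\rho,q}.
\]
\end{definition}

Such a bound persists if $\rho$ is increased or changed by a bounded factor. Bounds add under sums, multiply under products, survive expectations, and absorb powers of $\log N$. Since $\omega_\rho(x+y)\le\omega_\rho(x)\omega_\rho(y)$, we have
\begin{equation}\label{eq:translate}
|\tau_xg|_{\rho,q}\le\omega_\rho(x)^q|g|_{\rho,q},\qquad\text{and hence}\qquad|P^rg|_{\rho,q}\les|g|_{\rho,q}\quad\text{for }r\les\rho .
\end{equation}
In particular, if $f=O_\rho(A)$ and $\|b\,\omega_\rho^q\|_1\les\gamma$ for every $q$, then $\sum_yb(y)f\circ\tau_y=O_\rho(A\gamma)$.

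Let $X_r=\sum_{j=1}^rP^{r-j}\xi_j$. On deterministic functionals, $Q_rf(H)=\E f(P^rH+X_r)$ defines a semigroup. A Fourier computation gives
\begin{equation}\label{eq:cov}
\E[\nabla X_r(i)\nabla X_r(j)]=\frac1N\sum_{k\in\frac{2\pi}N\Z_N}\cos((i-j)k)\,\frac{1-\hat p(k)^{2r}}{1+\hat p(k)}.
\end{equation}
Thus $X_r$ converges in law, modulo constants, to a Gaussian field $X_\infty$ with $\E|X_\infty(x)-X_\infty(y)|^2\les|x-y|$. We write $\mm(f)=\E f(X_\infty)$. Then $\mm(Q_rf)=\mm(f)$, and $f=O_\rho(A)$ implies $|\mm(f)|\les N^\kappa A$ for every $\kappa>0$.

\begin{lemma}\label{lem:smoothing}
Write $v^{\rm ev}(x)=(v(x)+v(-x))/2$.
\begin{enumerate}[(i)]
\item\label{it:low} For $1\le\rho\le s\le N^2$ we have $|P^sg|_{\rho,q}\les(\rho/s)^{1/4}|g|_{s,q}$ and $|(P^sg)^{\rm ev}|_{\rho,q}\les(\rho/s)^{3/4}|g|_{s,q}$.
\item\label{it:square} For $\bar k\les\rho$ we have $\sum_y|P^k\tau_yg|_{\rho,2}^2\les\bar k^{-1}\rho^{1/2}\|g\|_2^2$.
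\item\label{it:gauss} For $k\geq1$, $k+r\les N^2$, $p\ge2$, and $\kappa>0$ we have $\|[P^rX_k]\|_{L^p}\les N^\kappa(k/(k+r))^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:smoothing}]
For $k\in\{1,2\}$ the kernel $\nabla^kp_s$ has sum zero, so \eqref{eq:heat} gives
\begin{equation}\label{eq:gradP}
|\nabla^kP^sg(x)|\les\bar s^{1/4-k/2}\omega_{\bar s}(x)^q|g|_{\bar s,q}.
\end{equation}
Let $v=P^sg$, $|g|_{s,q}=1$, $x\neq y$, and $\ell=|x|+|y|$. If $\ell\le\sqrt s$, then \eqref{eq:gradP} yields
\[
|v(x)-v(y)|\les|x-y|^{1/2}\ell^{1/2}s^{-1/4},\qquad|v^{\rm ev}(x)-v^{\rm ev}(y)|\les|x-y|^{1/2}\ell^{3/2}s^{-3/4},
\]
and we use $\ell\le\sqrt\rho\,(\omega_\rho(x)+\omega_\rho(y))$. If $\ell>\sqrt s$, we use $|v|_{s,q}\les1$ together with $\omega_s(x)+\omega_s(y)\le3\sqrt{\rho/s}\,(\omega_\rho(x)+\omega_\rho(y))$. As $q\ge2$, this proves item~\eqref{it:low}.

By \eqref{eq:heatdiff} and the Cauchy--Schwarz inequality, $|P^kg|_{\rho,2}^2\les\bar k^{-1}\sum_zg(z)^2\omega_\rho(z)^{-4}$. Summing over translates gives item~\eqref{it:square}. Finally, by \eqref{eq:heatdiff} each of the at most $N^2$ Gaussian quotients in $[P^rX_k]$ has variance $\les\sum_{j<k}(1+r+j)^{-1}\les\frac k{k+r}\log N$. This gives item~\eqref{it:gauss}.
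\end{proof}

\subsection{Decay under symmetry assumptions}

We call $f$ \emph{symmetric} if $f(H(-\cdot))=f(H)$, and \emph{odd} if $f(-H)=-f(H)$. Odd functionals satisfy $\mm(f)=0$. The next two lemmas show how symmetries speed up the decay of $Q_sf$.

\begin{lemma}\label{lem:decay}
Let $f=O_\rho(A)$ be deterministic and symmetric and let $\rho\le s\le N^2$. Then $Q_sf-\mm(f)=O_s(A(\rho/s)^{1/2})$. If $f$ is also odd, then $Q_sf=O_s(A(\rho/s)^{3/4})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
The functional $\tilde f(v)=\E f(v+X_s)$ is symmetric and $O_\rho(A)$. By symmetry, $D\tilde f(0)[v]=D\tilde f(0)[v^{\rm ev}]$. With $v=P^sH$ we therefore have
\[
Q_sf(H)=\tilde f(0)+D\tilde f(0)[v^{\rm ev}]+\int_0^1(1-t)D^2\tilde f(tv)[v,v]\,dt .
\]
By item~\eqref{it:low} of Lemma~\ref{lem:smoothing} the second term is $O_s(A(\rho/s)^{3/4})$. Every term in an $H$-derivative of the integral has at least two arguments of the form $P^sH$ or $P^sg_i$, so the integral is $O_s(A(\rho/s)^{1/2})$. Applying $\mm$ shows that $\tilde f(0)$ may be replaced by $\mm(f)$. If $f$ is odd, then $\tilde f(0)=0$ and $D^2\tilde f(0)=0$, and we use the Taylor remainder of third order.
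\end{proof}

\begin{lemma}\label{lem:local}
Let $g\in C^\infty(\R^{2L})$ be even with derivatives of polynomial growth, let $\E g(U)=0$, and let $0\le r\le N^2$. Then $Q_r(g\circ\Pi)=O_{\bar r}(\bar r^{-1/2})$. If in addition $\sum_{i,j}\E\,\partial_i\partial_jg(U)=0$, then $Q_r(g\circ\Pi)=O_{\bar r}(\bar r^{-1})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The part of \eqref{eq:cov} without $\hat p^{2r}$ is a Riemann sum of a smooth periodic function, so it equals $\E[U_iU_j]+O(N^{-3})$. In the other part we write $\cos((i-j)k)=1+O(k^2)$. This gives
\[
\E[\nabla X_r(i)\nabla X_r(j)]=\E[U_iU_j]-\gamma_r+O(\bar r^{-3/2}),\qquad 0\le\gamma_r\les\bar r^{-1/2},
\]
where $\gamma_r$ does not depend on $i,j$. Let $\Gamma_r(v)=\E g(v+\Pi X_r)$ and $\one=(1,\dots,1)$. Linear interpolation between the two covariance matrices yields
\[
\Gamma_r(0)=-\tfrac{\gamma_r}2\,\E D^2g(U)[\one,\one]+O(\bar r^{-1}),\qquad D^2\Gamma_r(0)[\one,\one]=\E D^2g(U)[\one,\one]+O(\bar r^{-1/2}).
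\]
We have $Q_r(g\circ\Pi)(H)=\Gamma_r(v)$ with $v=\Pi P^rH$. By \eqref{eq:gradP}, $v_0=O_{\bar r}(\bar r^{-1/4})$ and $v_j-v_0=O_{\bar r}(\bar r^{-3/4})$. Since $\Gamma_r$ is even, Taylor's formula with remainder of fourth order gives
\[
\Gamma_r(v)=\Gamma_r(0)+\tfrac12v_0^2\,D^2\Gamma_r(0)[\one,\one]+O_{\bar r}(\bar r^{-1}).
\]
Both claims follow.
\end{proof}

\section{Expansion of the nonlinear dynamics}\label{sec:expansion}

\subsection{Bounds for the Taylor coefficients of the flow}

In this subsection we replace $\delta$ in \eqref{eq:micro} by a parameter $\eta$ and show that, over $n$ steps, each power of $\eta$ costs a factor $n^{1/4}$. The constant $\nu$ is arbitrary here.

Let $\Phi_{a,b}(\eta,H)$ be the value at time $b$ of the recursion $H\mapsto PH+\eta\ff(H)-\eta^3\nu+\xi$ started from $H$ at time $a$. Let $[\eta^j]$ denote the $j$-th Taylor coefficient at $\eta=0$, and let $\Phi^{(j)}_{a,b}=[\eta^j]\Phi_{a,b}$. Then $\Phi^{(0)}_{a,b}(H)$ is $P^{b-a}H$ plus a copy of $X_{b-a}$. For $j\ge1$ the components of $\Phi^{(j)}_{a,b}$ are functionals. The recursion commutes with translations and reflections of $(H,\xi)$, and with the sign change of $(\eta,H,\xi)$. In particular,
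\begin{equation}\label{eq:parity}
\Phi^{(j)}_{a,b}(-H;-\xi)=(-1)^{j+1}\Phi^{(j)}_{a,b}(H;\xi).
\end{equation}
For an $\R^{\Z_N}$-valued $V$ which commutes with translations of $(H,\xi)$ we write $V=\cO_n(A)$ if
\[
V(\cdot)(0)=O_n(An^{1/4})\qquad\text{and}\qquad V(\cdot)(x)-V(\cdot)(0)=O_n(A|x|^{1/2})\quad\text{for }|x|\le\sqrt n .
\]

\begin{lemma}\label{lem:compose}
Let $i\in\N_0$ and $1\le n=b-a\les\rho$, and assume that $\Phi^{(j)}_{a,b}=\cO_n(n^{j/4})$ for $1\le j\le i$. Let $f=O_\rho(A)$ be independent of $\xi_{a+1},\dots,\xi_b$. Then $[\eta^i]f(\Phi_{a,b}(\eta,\cdot))=O_\rho(An^{i/4})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:compose}]
Let $1\le j\le i$ and $v=D^k\Phi^{(j)}_{a,b}(H)[g_1,\dots,g_k]$. Translation invariance and \eqref{eq:translate} give
\[
\|v(x)-v(y)\|_{L^p}\les N^\kappa n^{j/4}|x-y|^{1/2}\big(\omega_\rho(x)+\omega_\rho(y)\big)^{kq}w(H)^m\prod_l|g_l|_{\rho,q}.
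\]
Here we use the second bound in the definition of $\cO_n$ if $|x-y|\le\sqrt n$ and the first bound otherwise. Taking the maximum over $x,y$ costs $N^{2/p}$, and $p$ is arbitrary. Hence for $q'\ge\max\{kq,2\}$ the $L^p$-norm of $|v|_{\rho,q'}$ is $\les N^\kappa n^{j/4}w(H)^m\prod_l|g_l|_{\rho,q}$.

The coefficient in question is a finite linear combination of terms
\[
D^lf(\Phi^{(0)}_{a,b})[\Phi^{(j_1)}_{a,b},\dots,\Phi^{(j_l)}_{a,b}],\qquad j_1,\dots,j_l\ge1,\quad j_1+\dots+j_l=i.
\]
We differentiate these in $H$, condition on $\xi_{a+1},\dots,\xi_b$, and use Definition~\ref{def:O} for $f$ with a large $q'$. The claim follows from H\"older's inequality, the bound on $|v|_{\rho,q'}$, \eqref{eq:translate}, and item~\eqref{it:gauss} of Lemma~\ref{lem:smoothing}.
\end{proof}

\begin{proposition}\label{prop:flow}
For every $j\ge1$ we have $\Phi^{(j)}_{a,a+n}=\cO_n(n^{j/4})$, uniformly in $a$ and $1\le n\le N^2$.
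\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
We use induction on $j$. For an integer interval $I=[a,b]$ of length one let $E_I=\Phi^{(j)}_{a,b}$, which is $\ff$, $-\nu$, or $0$. For a longer interval let $a'=\lfloor(a+b)/2\rfloor$ and
\[
E_I=\sum_{i=1}^{j-1}[\eta^i]\,\Phi^{(j-i)}_{a',b}\big(\Phi_{a,a'}(\eta,\cdot)\big).
\]
The induction hypothesis and Lemma~\ref{lem:compose} give $E_I=\cO_{|I|}(|I|^{j/4})$. The flow property gives
\[
\Phi^{(j)}_{a,b}=P^{b-a'}\Phi^{(j)}_{a,a'}+\Phi^{(j)}_{a',b}\circ\Phi^{(0)}_{a,a'}+E_I .
\]
Bisecting $[0,n]$ repeatedly, down to unit intervals, we obtain
\begin{equation}\label{eq:sewing}
\Phi^{(j)}_{0,n}=\sum_{I=[a,b]}P^{n-b}E_I\circ\Phi^{(0)}_{0,a}.
\end{equation}
The intervals fall into $O(\log N)$ generations. Within a generation they have disjoint interiors and lengths in $[\ell,2\ell]$ for some integer $\ell\ge1$.

Let $\Lambda$ be one of the linear forms $g\mapsto g(0)$ and $g\mapsto|x|^{-1/2}(g(x)-g(0))$, where $1\le|x|\le\sqrt n$. Put $\gamma(s)=1$ in the first case and $\gamma(s)=s^{-1/4}$ in the second. It suffices to show that the contribution of one generation to $\Lambda\Phi^{(j)}_{0,n}$ is
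\begin{equation}\label{eq:target}
O_n\big(n^{(j+1)/4}\gamma(n)\big).
\end{equation}
Put $B=\ell^{(j+1)/4}$. At most one interval has $n-b<\ell$. It contributes $O_n(B\gamma(\ell))$, which is within \eqref{eq:target}, and we discard it. For the other intervals put $\gamma_I=\gamma(n-b)$. By \eqref{eq:heat} and \eqref{eq:heatdiff} we have $\Lambda P^{n-b}=\langle k_I,\cdot\rangle$ with $\|k_I\omega_n^q\|_1\les\gamma_I$ for every $q$. Hence
\[
V_I:=\langle k_I,E_I\circ\Phi^{(0)}_{0,a}\rangle=O_n(B\gamma_I),\qquad\sum_I\gamma_I\les\frac n\ell\gamma(n),\qquad\sum_I\gamma_I^2\les\frac n\ell\gamma(n)^2 .
\]
If $j\ge3$, then $Bn/\ell\le n^{(j+1)/4}$, and the triangle inequality gives \eqref{eq:target}.

Let now $j\in\{1,2\}$ and $e_I(H)=\E[E_I(H)(0)]$. We claim that
\begin{equation}\label{eq:eI}
Q_se_I=O_{\ell+s}\big(B(1+s/\ell)^{-1/2}\big),\qquad0\le s\le n.
\end{equation}
For $j=1$ only unit intervals contribute, $e_I=\ff(\cdot)(0)$, and Lemma~\ref{lem:local} applies. For $j=2$ the functional $e_I$ is symmetric, and it is odd by \eqref{eq:parity}, so Lemma~\ref{lem:decay} applies. This proves \eqref{eq:eI}. We decompose
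\[
V_I=\E V_I+(V_I-\E_aV_I)+\sum_{i\ge0,\ i\ell<a}V_{I,i},\qquad V_{I,i}=\E_{a-i\ell}V_I-\E_{\max\{a-(i+1)\ell,0\}}V_I .
\]
By \eqref{eq:eI}, $\E V_I=O_n(B\gamma_I(1+a/\ell)^{-1/2})$. By the Cauchy--Schwarz inequality the sum of these terms over $I$ is
\begin{equation}\label{eq:clt}
O_n\big(B(n/\ell)^{1/2}\gamma(n)\big).
\end{equation}
The terms $V_I-\E_aV_I$ are martingale differences as $I$ runs through the generation, and so are their derivatives at fixed $H,g_1,\dots,g_k$. By Burkholder's inequality their sum is also of the size \eqref{eq:clt}.

To bound $V_{I,i}$, write $i\ell=s+s'$ with $s=\lfloor i\ell/2\rfloor$. Then $\E_{a-i\ell}V_I=(Q_{s'}f)\circ\Phi^{(0)}_{0,a-i\ell}$, where
\[
f=\sum_yk_I(y)(Q_se_I)\circ\tau_y=O_n\big(B\gamma_I(1+i)^{-1/2}\big).
\]
Resampling the noise of the last $k\le\ell$ steps before time $a-i\ell$ changes the argument of $f$ by $P^{s'}(X-X')$, with two copies $X,X'$ of $X_k$. The mean value theorem and item~\eqref{it:gauss} of Lemma~\ref{lem:smoothing} give $V_{I,i}=O_n(B\gamma_I(1+i)^{-1})$. For fixed $i$ the $V_{I,i}$ are martingale differences, because the left endpoints of the intervals are at least $\ell$ apart. Burkholder's inequality and summation over $i$ give \eqref{eq:clt} once more. Since $B(n/\ell)^{1/2}\le n^{(j+1)/4}$, we have proved \eqref{eq:target}.
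\end{proof}

\subsection{Decay of the Cole--Hopf residual}

This subsection contains the central estimate of the article. Let $Z_n=e^{\lambda\delta H_n}$ and $\zeta_n=\exp(\lambda\delta\xi_n-\lambda^2\theta\delta^2/2)-1$. By \eqref{eq:micro},
\begin{equation}\label{eq:CH}
Z_{n+1}=\hat Z_n(1+\zeta_{n+1}),\qquad\hat Z_n(x)=PZ_n(x)+\delta^2Z_n(x)\,G(\delta,\tau_xH_n),
\end{equation}
where
\[
\eta^2G(\eta,H)=\exp\Big(\lambda\eta\theta\Delta H(0)+\eta^2\big(\lambda\ff(H)(0)+\tfrac{\lambda^2\theta}2\big)-\lambda\nu\eta^4\Big)-\sum_xp_1(x)e^{\lambda\eta(H(x)-H(0))}.
\]
The terms of order $0$ and $1$ in $\eta$ on the right cancel, so $G$ is smooth. For deterministic functionals $f$ define
\[
T^{(i)}_kf(H)=\E\,[\eta^i]\Big(e^{\lambda\eta(\Phi_{0,k}(\eta,H)(0)-H(0))}f\big(\Phi_{0,k}(\eta,H)\big)\Big).
\]
By the Markov property the formal power series $T_k=\sum_i\eta^iT_k^{(i)}$ form a semigroup, and $T_k^{(0)}=Q_k$. We never use convergence of these series. Since $P^kH(0)-H(0)+X_k(0)=O_k(k^{1/4})$, Lemma~\ref{lem:compose} and Proposition~\ref{prop:flow} show that
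\begin{equation}\label{eq:T}
f=O_\rho(A),\quad1\le k\le\min\{\rho,N^2\}\qquad\Longrightarrow\qquad T_k^{(i)}f=O_\rho(Ak^{i/4}).
\end{equation}
Let $G^{(j)}_r$ be the coefficient of $\eta^j$ in $T_rG$. It is a symmetric functional with $G_r^{(j)}(-H)=(-1)^jG_r^{(j)}(H)$.

\begin{proposition}\label{prop:residual}
There exists $\nu\in\R$, depending only on $\theta$ and $F$, such that for every $j\in\N_0$ we have $G^{(j)}_r=O_{\bar r}(\bar r^{j/4-1})$, uniformly in $0\le r\le N^2$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:residual}]
We have $G_0^{(0)}=g\circ\Pi$ with
\[
g(u)=\lambda\theta(F(u)-c_0)+\tfrac{\lambda^2\theta}2\big(1+\theta(u_0-u_{-1})^2-u_0^2-u_{-1}^2\big).
\]
By \eqref{eq:constants}, $2\E U_0^2-\theta\E(U_0-U_{-1})^2=1$, so $\E g(U)=0$. Moreover, $\sum_{i,j}\E\,\partial_i\partial_jg(U)=2\lambda^2\theta-2\lambda^2\theta=0$. Lemma~\ref{lem:local} therefore settles the case $j=0$.

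Let $j\ge1$ and assume the claim for all smaller orders. For $1\le k\le\bar r$ with $r+k\le N^2$, the semigroup property and \eqref{eq:T} give
\begin{equation}\label{eq:source}
G^{(j)}_{r+k}-Q_kG^{(j)}_r=\sum_{i=1}^jT_k^{(i)}G_r^{(j-i)}=O_{\bar r}\big(\bar r^{j/4-1}(k/\bar r)^{1/4}\big).
\end{equation}
We apply this along $r_i=\lfloor2^{-i}r\rfloor$ and obtain
\[
G^{(j)}_r=Q_rG_0^{(j)}+\sum_{i\ge0,\ r_i\ge1}Q_{r-r_i}B_i,\qquad G^{(j)}_0=O_1(1),\qquad B_i=O_{r_i}(r_i^{j/4-1}).
\]
All these functionals are symmetric, and they are odd if $j$ is odd. For $i\ge1$ we have $r-r_i\ge r/2\geq r_i$. We apply Lemma~\ref{lem:decay}, with the exponent $3/4$ if $j=1$ and with the exponent $1/2$ if $j\ge2$. This yields
\begin{equation}\label{eq:centered}
G^{(j)}_r-\mm(G^{(j)}_r)=O_{\bar r}(\bar r^{j/4-1}).
\end{equation}
For odd $j$ the mean vanishes. For $j\ge4$ it is $\les N^\kappa(1+\sum_ir_i^{j/4-1})$, which suffices.

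It remains to treat the mean for $j=2$, and this is where $\nu$ is chosen. The operators $T_k^{(i)}$ with $i\le3$ do not depend on $\nu$. Hence $G^{(0)}_r$ and $G^{(1)}_r$ do not depend on $\nu$, and $\mm(G^{(2)}_r)=a_N(r)-\lambda\nu$ with $a_N(r)$ independent of $\nu$. Summing \eqref{eq:source} over dyadic scales gives
\begin{equation}\label{eq:aN}
|a_N(r)-a_N(N^2)|\les N^\kappa\bar r^{-1/2}\qquad\text{for every }\kappa>0.
\end{equation}
We compare two tori of sizes $N\le N'\le2N$ at time $r=\lfloor N^{2-\kappa}\rfloor$. The number $G^{(2)}_r(0)$ is the expectation of a fixed smooth function, with polynomially bounded derivatives, of the values on $[-L,L]$ of
\[
X_r,\qquad\Phi^{(1)}_{0,r}(0)=\sum_{s<r}P^{r-1-s}\ff(X_s),\qquad\Phi^{(2)}_{0,r}(0)=\sum_{s<r}P^{r-1-s}D\ff(X_s)[\Phi^{(1)}_{0,s}(0)].
\]
Couple the two noises so that they agree for $|x|\le N/3$. Up to errors smaller than every power of $N$, the kernels $p_s$ with $s\le r$ agree on both tori and are supported in $|x|\le N/20$. Successively, the three fields agree in every $L^p$ up to such errors, at all times up to $r$, on $|x|\le N/4$, $|x|\le N/6$, and $|x|\le N/12$. Hence so do the two values of $G_r^{(2)}(0)$. By \eqref{eq:centered} and \eqref{eq:aN} we get $|a_N(N^2)-a_{N'}(N'^2)|\les N^{-1+2\kappa}$.

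Thus $a_N(N^2)$ has a limit $a_\infty$, and $|a_N(N^2)-a_\infty|\les N^{-1+2\kappa}$ for every $\kappa>0$. With $\nu=a_\infty/\lambda$, \eqref{eq:aN} gives the required bound on $\mm(G^{(2)}_r)$.
\end{proof}

From now on we fix this $\nu$, and hence $c=\nu/\theta$. We also need a bound for derivatives in $\ell^2$-directions.

\begin{corollary}\label{cor:gradient}
For all $j\in\N_0$ and $\kappa>0$ there exists $m$ such that for $0\le r\le N^2$ and all $H,g$ we have
\[
\Big(\sum_y\big|DG_r^{(j)}(\tau_yH)[\tau_yg]\big|^2\Big)^{1/2}\les N^\kappa\bar r^{j/4-1}w(H)^m\|g\|_2 .
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:gradient}]
We telescope $Q_kG^{(j)}_{r-k}$ along those $k\in\{0,1,2,4,\dots\}$ which satisfy $k\le r/2$. We use \eqref{eq:source} for the differences and Proposition~\ref{prop:residual} for the last term. This writes $G^{(j)}_r$ as a sum of $O(\log N)$ terms $Q_kf$ with $f=O_{\bar r}(\bar r^{j/4-1}(\bar k/\bar r)^{1/4})$. Now $DQ_kf(H)[g]=\E Df(P^kH+X_k)[P^kg]$. The claim follows from item~\eqref{it:square} of Lemma~\ref{lem:smoothing}, because $(\bar k/\bar r)^{1/4}\,\bar k^{-1/2}\bar r^{1/4}\le1$.
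\end{proof}

\section{Perturbation estimates for the stochastic heat equation}\label{sec:she}

In the rest of the article all times are at most $n_T$, and $\varepsilon>0$ is fixed and smaller than a numerical constant. We write $V\prec a$ if $\|V\|_{L^p}\le C_{p,\varepsilon}N^{c_*\varepsilon}a$ for every $p\geq2$, uniformly in all indices. Here $c_*$ is a numerical constant. It may grow from line to line, but it never depends on $p$, $\varepsilon$, or the data. The relation $\prec$ is preserved by products and by maxima over polynomially many indices.

We repeatedly use the following Gronwall inequality, which is proved with the weight $e^{-an/N^2}$ for large $a$: if $0\le x_n\les A+\delta^2\sum_{k<n}(n-k)^{-1/2}x_k$ for $n\le n_T$, then $x_n\les A$.

\subsection{Moment bounds for the discrete equation}

We compare both the scheme and the continuous equation with the directed polymer
\[
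S_0=Z_0,\qquad S_{n+1}=(PS_n)(1+\zeta_{n+1}).
\]

\begin{lemma}\label{lem:polymer}
\begin{enumerate}[(i)]
\item\label{it:S} For every $p\ge2$ we have $\|S_n(x)\|_{L^p}+\|1/S_n(x)\|_{L^p}\les1$ and $\|S_n(x)-S_n(y)\|_{L^p}^2\les\delta^2|x-y|\log N$.
\item\label{it:phi} Let $\varphi_0=\one_{\{x\}}$ and $\varphi_{k+1}=P((1+\zeta_{k+1})\varphi_k)$. Then $\|\varphi_k\|_1\prec1$, $\|\varphi_k\|_2\prec\bar k^{-1/4}$, and $\|\varphi_k\|_*\prec\bar k^{-3/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:polymer}]
The $\zeta_n(x)$ are independent and centered, with $\|\zeta_n(x)\|_{L^p}\les\delta$. We apply Burkholder's inequality to $S_n=P^nS_0+\sum_{k<n}P^{n-1-k}(\zeta_{k+1}PS_k)$. Together with the Gronwall inequality and \eqref{eq:heatdiff}, this bounds the positive moments and the increments.

For the negative moments we use Ehrhard's inequality~\cite{Ehr} in the manner of Paouris \& Valettas~\cite{PV}. It implies that, for a convex function $V$ of a Gaussian vector, the function $\beta(t)=\mathcal N^{-1}(\P(V\le t))$ is concave, where $\mathcal N$ is the standard normal distribution function. The variable $V=\log S_n(x)$ is convex in $\xi$, being the logarithm of a sum of exponentials of affine functions. Since $\E S_n(x)\ge\min S_0$, the Paley--Zygmund and Markov inequalities give constants $a<b$ and $\alpha\in(0,1)$ with $\P(V\le a)\le1-\alpha$ and $\P(V\le b)\ge1-\alpha/2$. By concavity, $\beta(t)$ tends to $-\infty$ at least linearly as $t\to-\infty$, uniformly in $N,n,x$. So $V$ has a Gaussian lower tail. This proves item~\eqref{it:S}.

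The sum $\|\varphi_k\|_1$ has the law of $S_k(x)$ for the initial condition $1$, so $\|\varphi_k\|_1\prec1$. Next, $\varphi_k=p_k(\cdot-x)+\sum_{j<k}P^{k-j}(\zeta_{j+1}\varphi_j)$. Let $a_k=\sum_y\|\varphi_k(y)\|_{L^p}^2$ and $b_k=\max_y\|\varphi_k(y)\|_{L^p}^2$. Burkholder's inequality, \eqref{eq:heat}, and \eqref{eq:heatdiff} give
\begin{align*}
a_k&\les\bar k^{-1/2}+\delta^2\textstyle\sum_{j<k}(k-j)^{-1/2}a_j,\\
b_k&\les\bar k^{-1}\big(1+\delta^2\textstyle\sum_{j<k/2}a_j\big)+\delta^2\sum_{k/2\le j<k}(k-j)^{-1/2}b_j,\\
\frac{\|\varphi_k(y)-\varphi_k(z)\|_{L^p}^2}{|y-z|}&\les\bar k^{-3/2}\big(1+\delta^2\textstyle\sum_{j<k/2}a_j\big)+\delta^2\sum_{k/2\le j<k}(k-j)^{-1}b_j .
\end{align*}
The Gronwall inequality, applied to the last term of the first line, bounds that term by a multiple of $\delta^2$. As $\delta^2\les\bar k^{-1/2}$, we get $a_k\les\bar k^{-1/2}$. Applied to $\bar kb_k$, it gives $b_k\les\bar k^{-1}$. The third line is then $\les\bar k^{-3/2}\log N$. This proves item~\eqref{it:phi}.
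\end{proof}

\subsection{Weak error estimates for martingale perturbations}

The next proposition shows that only the conditional covariance of a perturbation matters for the weak error. We call $\varrho$ a \emph{local error at time $n$} if $\varrho=\E_n\varrho$, $\E\varrho\prec\delta^2$, and $\E_{n-r}\varrho\prec\delta\bar r^{-1/4}$ for $0\le r\le n$.

\begin{proposition}\label{prop:perturb}
Let $Y$ be adapted with $Y_0=S_0$, $Y_{n+1}=PY_n+M_{n+1}$, and $\E_nM_{n+1}=0$. Assume, uniformly in deterministic $\varphi$, that
\begin{equation}\label{eq:A1}
\langle\varphi,M_{n+1}-\zeta_{n+1}PY_n\rangle\prec\delta^2\|\varphi\|_2 .
\end{equation}
\begin{enumerate}[(i)]
\item\label{it:strong} We have $\|Y_n-S_n\|_\infty\prec\delta$.
\item\label{it:localerr} Let $\varrho$ be a vector of at most $N$ local errors at time $n$. Let $\Xi$ be a random map, independent of $W$, with $\|\Xi(v)\|_1\le B(1+\|v\|_\infty)$ and $\|\Xi(v)-\Xi(v')\|_1\le B(1+\|v\|_\infty)\|v-v'\|_\infty$, where $B\prec b$. Then $\E\langle\Xi(Y_n),\varrho\rangle\prec\delta^2b$.
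\item\label{it:lind} Assume in addition that there are local errors $\varrho_n(y)$ at time $n$ and random variables $B_n\prec1$ such that for all $\varphi,\psi$ we have
\begin{equation}\label{eq:A2}
\Big|\E_n\big[\langle\varphi,M_{n+1}\rangle\langle\psi,M_{n+1}\rangle\big]-\lambda^2\theta\delta^2\langle\varphi\psi,(PY_n+\varrho_n)^2\rangle\Big|\le B_n\delta^3\big(\|\varphi\|_1\|\psi\|_*+\|\varphi\|_*\|\psi\|_1\big).
\end{equation}
Let $\Theta\in C^3(\R^{\Z_N})$ satisfy $\sup_v\sum_{x_1,\dots,x_l}|\partial_{x_1}\cdots\partial_{x_l}\Theta(v)|\prec1$ for $0\le l\le3$. Then $\E\Theta(Y_m)-\E\Theta(S_m)\prec\delta^2$ for all $m\le n_T$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:perturb}]
Let $x_n=\max_y\|Y_n(y)-S_n(y)\|_{L^p}^2$. Duhamel's formula, Burkholder's inequality, and \eqref{eq:A1} give $x_n\les\sum_{k<n}(n-k)^{-1/2}(\delta^2x_k+N^{c_*\varepsilon}\delta^4)$. This implies item~\eqref{it:strong}. Consequently $\|Y_n\|_\infty\prec1$ and
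\begin{equation}\label{eq:Mbound}
\langle\varphi,M_{n+1}\rangle\prec\delta\|\varphi\|_2.
\end{equation}
By Duhamel's formula and \eqref{eq:heatdiff} we get $[Y_n]\prec\delta$, and then $\|Y_n-Y_{n-r}\|_\infty\prec\delta r^{1/4}$. Let $r_i$ run through $0,1,2,4,\dots,n$. Then
\[
\E\langle\Xi(Y_n),\varrho\rangle=\langle\E\,\Xi(Y_0),\E\varrho\rangle+\sum_i\E\big\langle\Xi(Y_{n-r_i})-\Xi(Y_{n-r_{i+1}}),\E_{n-r_i}\varrho\big\rangle .
\]
Each of these $O(\log N)$ terms is $\prec\delta^2b$. This proves item~\eqref{it:localerr}.

Let $\zeta'$ be a copy of $\zeta$ which is independent of $W$. Let $\cG_n=(1+\zeta'_m)P\cdots(1+\zeta'_{n+1})P$ and $\cG_m=\mathrm{Id}$. Then
\[
\E\Theta(Y_m)-\E\Theta(S_m)=\sum_{n<m}\E\Big[\Theta\big(\cG_{n+1}(PY_n+M_{n+1})\big)-\Theta\big(\cG_{n+1}(PY_n+\zeta'_{n+1}PY_n)\big)\Big].
\]
Fix $n$ and put $k=m-n$. The rows $\varphi_x$ of $\cG_{n+1}$ are independent of $(W,\zeta'_{n+1})$. By Lemma~\ref{lem:polymer} they satisfy $\|\varphi_x\|_1\prec1$, $\|\varphi_x\|_2\prec k^{-1/4}$, and $\|\varphi_x\|_*\prec k^{-3/4}$. We expand both values of $\Theta$ around $\cG_{n+1}PY_n$. The terms of first order have mean zero. By \eqref{eq:Mbound} and its analogue for $\zeta'_{n+1}PY_n$, the remainders of third order are $\prec\delta^3k^{-3/4}$.

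The increment $\zeta'_{n+1}PY_n$ satisfies \eqref{eq:A2} with $\varrho_n=0$. Up to an error $\prec\delta^3k^{-3/4}$, the terms of second order therefore contribute
\[
\tfrac12\lambda^2\theta\delta^2\,\E\sum_{x,x'}\partial_x\partial_{x'}\Theta(\cG_{n+1}PY_n)\,\big\langle\varphi_x\varphi_{x'},2\varrho_nPY_n+\varrho_n^2\big\rangle .
\]
We have $\|\varphi_x\varphi_{x'}\|_1\prec k^{-1/2}$. Hence the part with $\varrho_n^2$ is $\prec\delta^4k^{-1/2}$. The other part obeys the same bound, by item~\eqref{it:localerr} with $\Xi(v)=\sum_{x,x'}\partial_x\partial_{x'}\Theta(\cG_{n+1}Pv)\varphi_x\varphi_{x'}Pv$. Since $\delta\les k^{-1/4}$, the $n$-th summand is $\prec\delta^3k^{-3/4}$. The sum is thus $\prec\delta^3n_T^{1/4}\les\delta^2$.
\end{proof}

\subsection{The continuous equation as a martingale perturbation}

We now check that the continuous equation fits into Proposition~\ref{prop:perturb}. Recall that $\cZ$ is strictly positive (Mueller~\cite{Mue}), has bounded moments, and satisfies $\|\cZ(t,x)-\cZ(s,y)\|_{L^p}\les|t-s|^{1/4}+|x-y|^{1/2}$ on $[0,T]\times\T$ (cf.\ Walsh~\cite{Wal}).

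\begin{lemma}\label{lem:continuum}
Let $Y'_0=S_0$ and $Y'_{n+1}(y)=PY'_n(y)+\lambda N\int_{C_{n,y}}\cZ\,dW$. Then $Y'$ satisfies \eqref{eq:A1} and \eqref{eq:A2}, and $\cZ(t_n,x)-Y'_n(\lfloor Nx\rfloor)$ is a local error at time $n$, uniformly in $x\in\T$. Moreover, all moments of $1/\cZ(t,x)$ are bounded on $[0,T]\times\T$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:continuum}]
Let $(t,x)\in C_{n,y}$ and $i\in\{0,1\}$. The mild formulations give
\begin{multline*}
\E_n\cZ(t,x)-P^iY'_n(y)=\big(\hk_t*e^{\lambda h_0}\big)(x)-P^{n+i}S_0(y)\\
+\lambda\sum_{k<n}\int_{t_k}^{t_{k+1}}\!\!\int_\T\big(\hk_{t-s}(x-z)-Np_{n+i-1-k}(y-\lfloor Nz\rfloor)\big)\cZ(s,z)\,W(ds,dz).
\end{multline*}
The deterministic term is $O(1/N)$, by \eqref{eq:lclt} and the Lipschitz continuity of $h_0$. The squared $L^2$-norm of the $k$-th kernel is $\les\delta^2(n-k)^{-3/2}$. This follows from \eqref{eq:lclt} if $n-k\ge2$, and by bounding the two kernels separately if $n-k=1$. Hence the left side is a local error at time $n$. In particular, $\cZ(t,x)-PY_n'(y)\prec\delta$ on $C_{n,y}$.

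Since $\delta\xi_{n+1}(y)=NW(C_{n,y})$, we have
\[
\big(M_{n+1}-\zeta_{n+1}PY'_n\big)(y)=\lambda N\int_{C_{n,y}}\big(\cZ-PY'_n(y)\big)\,dW-\big(\zeta_{n+1}-\lambda\delta\xi_{n+1}\big)(y)\,PY'_n(y).
\]
The variables $(\zeta_{n+1}-\lambda\delta\xi_{n+1})(y)$ are independent and centered with $L^p$-norms $\les\delta^2$. So Burkholder's inequality gives \eqref{eq:A1}.

Let $\varrho_n(y)$ be the average of $\E_n\cZ-PY'_n(y)$ over $C_{n,y}$, which is a local error. The conditional covariance matrix of $M_{n+1}$ is diagonal. Its $y$-th entry is $\lambda^2\theta\delta^2$ times the average of $\E_n[\cZ^2]$ over $C_{n,y}$. This average differs from $(PY'_n+\varrho_n)^2(y)$ by a variance which is $\prec\delta^2$. This gives \eqref{eq:A2}.

Item~\eqref{it:strong} of Proposition~\ref{prop:perturb} now shows that $\cZ(t_n,x)-S_n(\lfloor Nx\rfloor)\prec\delta$. Letting $N\to\infty$ with $t_n\to t$, we obtain the last claim from Lemma~\ref{lem:polymer} and Fatou's lemma.
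\end{proof}

\section{Weak convergence rates for the explicit schemes}\label{sec:rates}

\subsection{The corrected Cole--Hopf transform}

In this subsection we use Section~\ref{sec:expansion} to bring the scheme into the form required by Proposition~\ref{prop:perturb}. The same argument supplies the a priori bounds for the scheme. We call an event \emph{overwhelmingly likely} if its complement has probability $\les N^{-a}$ for every $a$.

\begin{proposition}\label{prop:scheme}
There exist a process $Y$ as in Proposition~\ref{prop:perturb}, which satisfies \eqref{eq:A1} and \eqref{eq:A2} with $\varrho_n=0$, and an overwhelmingly likely event on which for all $n\le n_T$ we have
\[
h^N_n=\delta H_n,\qquad w(H_n)+\|Z_n\|_\infty+\|1/Z_n\|_\infty+\|\ff(H_n)\|_\infty\le N^\varepsilon,\qquad\|Z_n-Y_n\|_\infty\le N^{c_*\varepsilon}\delta^2 .
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:scheme}]
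Let $R=\lfloor N^{2-4\varepsilon}\rfloor$ and $J=\lceil2/\varepsilon\rceil$, so that $\delta R^{1/4}\le N^{-\varepsilon}$ and $(\delta R^{1/4})^J\le N^{-2}$. Put
\[
g_r=\sum_{j=0}^J\delta^jG_r^{(j)},\qquad\Psi(H)=e^{\lambda\delta H(0)}\sum_{r<R}g_r(H),\qquad\Psi_n(y)=\Psi(\tau_yH_n),\qquad\mathcal D_{n+1}=\Psi_{n+1}-\E_n\Psi_{n+1}.
\]
By Proposition~\ref{prop:residual}, $g_r=O_{\bar r}(\bar r^{-1})$ for $r\le R$. For $K=N^\kappa$ let $\sigma$ be the minimum of $n_T$ and the first $n$ with
\begin{equation}\label{eq:exit}
w(H_n)+\|Z_n\|_\infty+\|1/Z_n\|_\infty>K .
\end{equation}
Below we use Proposition~\ref{prop:residual} and Corollary~\ref{cor:gradient} only for $j\le J$, for at most $J+1$ derivatives, and with the loss $N^\varepsilon$. Thus only finitely many powers of $K$ occur, and their exponents do not depend on $\kappa$. We fix $\kappa>0$ so small that all of them are at most $N^{\varepsilon/2}$.

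\emph{Step 1: the corrector equation.} Let $w(H)\le K$, $|\eta|\le\delta$, and $H'=PH+\eta\ff(H)-\eta^3\nu+\xi_1$. The function
\[
\eta\mapsto\E\big[e^{\lambda\eta(H'(0)-H(0))}G^{(j)}_r(H')\big]
\]
is smooth and has the Taylor coefficients $T^{(i)}_1G^{(j)}_r(H)$. The deterministic part of the exponent is bounded. Hence the derivatives of order at most $J+1$ are $\les N^{c_*\varepsilon}\bar r^{j/4-1}$. We expand to order $J-j$, set $\eta=\delta$, multiply by $\delta^j$, and sum over $j$. This gives
\[
\big|\E\big[e^{\lambda\delta(H'(0)-H(0))}g_r(H')\big]-g_{r+1}(H)\big|\les N^{c_*\varepsilon}\delta^{J+1}\bar r^{J/4-1}.
\]
The sum of the right side over $r<R$ is $\les N^{c_*\varepsilon}\delta^4$. The same bound holds for $|g_R(H)|$ and for $|g_0(H)-G(\delta,H)|$. On $\{n<\sigma\}$ we therefore have
\[
\big|Z_n(y)G(\delta,\tau_yH_n)-\Psi_n(y)+\E_n\Psi_{n+1}(y)\big|\les N^{c_*\varepsilon}\delta^4 .
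\]
Define $Y_0=S_0$ and $Y_{n+1}=PY_n+M_{n+1}$, where
\[
M_{n+1}=\hat Z_n\zeta_{n+1}+\delta^2\mathcal D_{n+1}\quad\text{if }n<\sigma,\qquad M_{n+1}=\zeta_{n+1}PY_n\quad\text{if }n\ge\sigma.
\]
By \eqref{eq:CH}, on $\{n<\sigma\}$ we obtain
\[
Z_{n+1}-Y_{n+1}=P(Z_n-Y_n)+\delta^2(\Psi_n-\Psi_{n+1})+O(N^{c_*\varepsilon}\delta^6).
\]
Conditioning on the previous step shows that $\max_{n\le\sigma}\|\Psi_n\|_\infty\prec1$. We apply Duhamel's formula and sum by parts, using $\|p_{r+1}-p_r\|_1\les1/\bar r$ and $n_T\les\delta^{-4}$. This yields
\begin{equation}\label{eq:ZY}
\max_{n\le\sigma}\|Z_n-Y_n\|_\infty\prec\delta^2,\qquad\text{and hence}\qquad\max_{n<\sigma}\|\hat Z_n-PY_n\|_\infty\prec\delta^2 .
\end{equation}

\emph{Step 2: the martingale.} On $\{n\ge\sigma\}$ the left side of \eqref{eq:A1} vanishes. On $\{n<\sigma\}$ we regard $\langle\varphi,\Psi_{n+1}\rangle$ as a function of $\xi_{n+1}$. By Corollary~\ref{cor:gradient} and the Cauchy--Schwarz inequality, its gradient has Euclidean norm $\les N^{c_*\varepsilon}\|Z_{n+1}\|_\infty w(H_{n+1})^m\|\varphi\|_2$. The Gaussian Poincar\'e inequality in $L^p$ gives
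\begin{equation}\label{eq:D}
\big(\E_n|\langle\varphi,\mathcal D_{n+1}\rangle|^p\big)^{1/p}\les N^{c_*\varepsilon}\|\varphi\|_2 .
\end{equation}
Together with \eqref{eq:ZY} this proves \eqref{eq:A1}. In particular $\|Y_n\|_\infty\prec1$, and \eqref{eq:A2} holds on $\{n\ge\sigma\}$.

We check \eqref{eq:A2} on $\{n<\sigma\}$. Errors of size $\delta^4\|\varphi\|_2\|\psi\|_2$ are admissible, because $2\|\varphi\|_2\|\psi\|_2\le\|\varphi\|_1\|\psi\|_\infty+\|\varphi\|_\infty\|\psi\|_1$. By \eqref{eq:ZY} the covariance of $\hat Z_n\zeta_{n+1}$ gives the main term up to such an error. By \eqref{eq:D} the covariance of $\delta^2\mathcal D_{n+1}$ is such an error, and in the two cross terms we may replace $\zeta_{n+1}$ by $\lambda\delta\xi_{n+1}$. Gaussian integration by parts gives
\[
\lambda\delta^3\,\E_n\big[\langle\varphi,\mathcal D_{n+1}\rangle\langle\psi\hat Z_n,\xi_{n+1}\rangle\big]=\lambda\theta\delta^3\sum_y\varphi(y)\,\E_nD\Psi(\tau_yH_{n+1})\big[\tau_y(\psi\hat Z_n)\big].
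\]
Since $g_r=O_{\bar r}(\bar r^{-1})$, we have $\E_n|D\Psi(\tau_yH_{n+1})[v]|\les N^{c_*\varepsilon}\|v\|_*$ for all $v$. Since $\|\hat Z_n\|_*\les N^{\varepsilon}\delta$, we have $\|\psi\hat Z_n\|_*\les N^{\varepsilon}\|\psi\|_*$. Thus this cross term is $\les N^{c_*\varepsilon}\delta^3\|\varphi\|_1\|\psi\|_*$, and the other one is symmetric. This proves \eqref{eq:A2}.

\emph{Step 3: removal of the stopping time.} Let $H^S_n=(\lambda\delta)^{-1}\log S_n$. By \eqref{eq:ZY} and item~\eqref{it:strong} of Proposition~\ref{prop:perturb}, $\max_{n\le\sigma}\|Z_n-S_n\|_\infty\prec\delta$. Combine this with Lemma~\ref{lem:polymer}, item~\eqref{it:gauss} of Lemma~\ref{lem:smoothing}, and Markov's inequality. It is then overwhelmingly likely that for all $k\le n\le\sigma$ we have
\[
\|Z_n\|_\infty+\|1/Z_n\|_\infty+[H^S_n]+[\Phi^{(0)}_{n-k,n}(0)]\le N^{\kappa/2},\qquad\|H_n-H_n^S\|_\infty\le N^{c_*\varepsilon}.
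\]
Let $k=\min\{n,\lfloor N^{1/4}\rfloor\}$. By \eqref{eq:micro}, for $n\le\sigma$,
\begin{equation}\label{eq:short}
\big\|H_n-P^kH_{n-k}-\Phi^{(0)}_{n-k,n}(0)\big\|_\infty\les\delta kN^\varepsilon\le N^{\varepsilon-1/4}.
\end{equation}
By \eqref{eq:heatdiff}, $[P^kg]\les\bar k^{-1/4}\|g\|_\infty$. We apply this to $g=H_{n-k}-H^S_{n-k}$, which vanishes if $k=n$. We obtain $[H_n]\les N^{\kappa/2}+N^{c_*\varepsilon-1/16}$. For $c_*\varepsilon<1/16$ and large $N$, it follows that \eqref{eq:exit} fails for all $n\le\sigma$. Hence $\sigma=n_T$ on this event. As $\delta K\to0$, no indicator in \eqref{eq:scheme} vanishes there. The last claim follows from \eqref{eq:ZY} and Markov's inequality.
\end{proof}

\subsection{Upper and lower error bounds}

We can now prove the main theorem. Because of the indicator in \eqref{eq:scheme}, every $L^p$-norm of $\max_n\|h^N_n\|_\infty$ is bounded by a power of $N$. The complement of the event in Proposition~\ref{prop:scheme} is therefore negligible in all expectations below.

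\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\chi\in C^3(\R)$ with $\chi(z)=\lambda^{-1}\log z$ on $[N^{-\varepsilon},N^\varepsilon]$, with $|\chi|\les\log N$, and with derivatives of order at most three bounded by a multiple of $N^{3\varepsilon}$. Then
\[
\Theta(v)=f\Big(\int_\T\chi\big(v(\lfloor Nx\rfloor)\big)\,\mu(dx)\Big)
\]
satisfies the assumption in item~\eqref{it:lind} of Proposition~\ref{prop:perturb}, uniformly in $\mu$. Let $Y$ and $Y'$ be the processes from Proposition~\ref{prop:scheme} and Lemma~\ref{lem:continuum}. Propositions~\ref{prop:scheme} and~\ref{prop:perturb} give
\[
\E f\Big(\int h^N(t_n)\,d\mu\Big)-\E\Theta(Y_n)\prec\delta^2,\qquad\E\Theta(Y_n)-\E\Theta(S_n)\prec\delta^2,\qquad\E\Theta(S_n)-\E\Theta(Y'_n)\prec\delta^2 .
\]
Let $\varrho(x)=\cZ(t_n,x)-Y'_n(\lfloor Nx\rfloor)$, which is a local error. By Taylor's formula, up to a remainder $\prec\delta^2$ we have
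\[
f\Big(\int\chi(\cZ(t_n))\,d\mu\Big)-\Theta(Y'_n)=\sum_{i=1}^d\int_\T\Xi_{i,x}(Y'_n)\,\varrho(x)\,\mu_i(dx),
\]
where $\Xi_{i,x}(v)=\partial_if\big(\int\chi(v(\lfloor N\cdot\rfloor))\,d\mu\big)\,\chi'(v(\lfloor Nx\rfloor))$. By item~\eqref{it:localerr} of Proposition~\ref{prop:perturb} the expectation of the right side is $\prec\delta^2$. Finally, $\cZ$ and $1/\cZ$ have bounded moments of all orders, so $\|\chi(\cZ(t_n,x))-h(t_n,x)\|_{L^p}$ is smaller than every power of $N$. The total error is thus $\les N^{-1+c_*\varepsilon}$. As $\varepsilon$ can be arbitrarily small, this proves item~\eqref{it:weak}. The constant depends on $f$ only through the growth bounds for $f$ and its first three derivatives.

For item~\eqref{it:tv}, let $\beta_t=W([0,t]\times\T)$. This is a standard Brownian motion, independent of $W^\circ(dt,dx)=W(dt,dx)-d\beta_t\,dx$. The recursion \eqref{eq:scheme} commutes with the addition of constants, so $h^N(t_n,x)-\beta_{t_n}$ is a function of $W^\circ$. By It\^o's formula, $e^{-\lambda\beta_t+\lambda^2t/2}\cZ(t)$ solves the stochastic heat equation driven by $W^\circ$. So $h(t,x)-\beta_t$ is a function of $W^\circ$ as well. Given a Borel set $A$, we define $f(v)=\P(v+\beta_{t_n}\in A)$. Then
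\[
\P(h^N(t_n,x)\in A)-\P(h(t_n,x)\in A)=\E f\big(h^N(t_n,x)-\beta_{t_n}\big)-\E f\big(h(t_n,x)-\beta_{t_n}\big).
\]
Let $\phi_N$ be the difference of the characteristic functions of $h^N(t_n,x)$ and $h(t_n,x)$. The independent Gaussian summand gives $|\phi_N(s)|\le2e^{-t_*s^2/2}$. Item~\eqref{it:weak}, applied to $\cos(s\,\cdot)$ and $\sin(s\,\cdot)$, gives $|\phi_N(s)|\les(1+|s|)^3N^{-1+\varepsilon}$. We use the second bound for $|s|\le\log N$ and the first one otherwise. By Fourier inversion the two densities differ uniformly by at most a multiple of $N^{-1+2\varepsilon}$. By Proposition~\ref{prop:scheme} and Lemma~\ref{lem:continuum}, both laws have mass $\les N^{-1}$ outside $[-N^\varepsilon,N^\varepsilon]$. Hence the displayed difference is $\les N^{-1+3\varepsilon}$, uniformly in $A$. This proves item~\eqref{it:tv}.

For item~\eqref{it:lower}, let $n=n_T$, $t=t_n$, and $k=\lfloor N^{1/4}\rfloor$. By \eqref{eq:short}, \eqref{eq:gradP}, and Proposition~\ref{prop:scheme}, the variable $\sqrt N\,\nabla h_n^N(0)$ differs from a copy of $\nabla X_k(0)$ by $o(1)$ in $L^2$. So \eqref{eq:cov} gives
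\begin{equation}\label{eq:low1}
N\,\E\big|h^N(t,1/N)-h^N(t,0)\big|^2\to\E U_0^2=\frac1{2\sqrt{1-2\theta}} .
\end{equation}
In the mild formula for $\cZ(t,1/N)-\cZ(t,0)$, the initial condition and the noise before time $t-1/N$ contribute $O(N^{-3/4})$ in every $L^p$. In the remaining integral the H\"older continuity of $\cZ$ allows us to freeze the integrand. In every $L^p$ we obtain
\[
\cZ(t,\tfrac1N)-\cZ(t,0)=\lambda\cZ(t-\tfrac1N,0)\int_{t-1/N}^t\int_\T\big(\hk_{t-s}(\tfrac1N-z)-\hk_{t-s}(-z)\big)W(ds,dz)+o(\delta).
\]
The Gaussian integral has variance $(\frac12+o(1))N^{-1}$. Dividing by $\cZ(t,0)$, expanding the logarithm, and using the negative moments from Lemma~\ref{lem:continuum}, we get
\begin{equation}\label{eq:low2}
N\,\E\big|h(t,1/N)-h(t,0)\big|^2\to\tfrac12 .
\end{equation}
The difference of second moments in item~\eqref{it:lower} is a bounded quadratic form $\mathcal B_N(\psi)$ on the Banach space $\{\psi\in L^1(\T)\colon\int\psi=0\}$. We evaluate it at $a^{-1}(\one_{[1/N,1/N+a)}-\one_{[0,a)})$ and let $a\to0$. The limits in \eqref{eq:low1} and \eqref{eq:low2} differ, so $\liminf_NN\|\mathcal B_N\|>0$. Suppose that $N\log N\,\mathcal B_N(\psi)$ were bounded in $N$ for every $\psi$. Polarization and two applications of the uniform boundedness principle would then bound $N\log N\,\|\mathcal B_N\|$. This contradiction proves item~\eqref{it:lower}.
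\end{proof}

\end{document}
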